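# Aspect-ratio scaling and independence of boundary conditions in the two-dimensional Gaussian Ising spin glass: a proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study zero-temperature domain-wall energies of $L\times M$ Ising spin glasses with Gaussian bonds by exact methods. For periodic–antiperiodic boundary conditions we prove aspect-ratio scaling up to absolute constants. One function $\varepsilon$ gives the mean energy as $\varepsilon(M)M/L$ for $L\ge M$ and as $\varepsilon(L)\sqrt{M/L}$ for $L\le M$. At every fixed aspect ratio, a wall forced into a system with free boundaries has the same mean energy, again up to constants. Hence the stiffness exponent depends neither on the aspect ratio nor on which of the two boundary conditions is used. No power law is assumed. The proof replaces the ground-state matching problem by a directed contraction algorithm that can be run locally.

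## I. Introduction

The low-temperature behavior of a spin glass is governed by the stiffness exponent $\theta$, which describes how the energy of a domain wall changes with its size. In two dimensions, two ways of creating the wall gave $-0.282(2)$ and $-0.266(2)$ on squares [1]. Carter, Bray and Moore [2] proposed aspect-ratio scaling to resolve such discrepancies. With this method Hartmann, Bray, Carter, Moore and Young [3] found numerically a common value $\theta=-0.287(4)$. The most precise later estimate is $-0.2793(3)$ [4].

The scaling form and the independence of boundary conditions have remained heuristic and numerical. The published rigorous result known to us is the bound $\theta\le(d-1)/2$ [5,6], which compares neither shapes nor boundary conditions. Here we prove both comparisons, uniformly in the system size.

The model has $L\times M$ spins $S_i=\pm1$ on the square lattice, with
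$$\mathcal H=-\sum_{\langle i,j\rangle}J_{ij}S_iS_j$$
and independent standard Gaussian $J_{ij}$. The boundaries in the $y$-direction are free. Following Ref. [3], $E_{\rm DW}$ is the absolute change of the ground-state energy under one of two perturbations.

(i) **P-AP:** the boundary condition in the $x$-direction is changed from periodic to antiperiodic.

(ii) **F-DW:** starting from the ground state with free boundaries, the two end spins of every row are forced to reverse their relative orientation.

With $R=L/M$, the prediction [2,3] is $\langle E_{\rm DW}\rangle=M^\theta F(R)$, where
$$F(R)\sim\begin{cases}R^{-1}&R\to\infty,\\ R^{\theta-1/2}&R\to0\ \text{(P-AP)},\\ R^{\theta-1}&R\to0\ \text{(F-DW)}.\end{cases}\tag{1}$$
We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants.

**Theorem.** *There are a positive function $\varepsilon(n)$ and constants $n_0,C,\delta>0$ such that the following holds for all $L,M\ge n_0$. For P-AP, with absolute constants,*
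$$\langle E_{\rm DW}\rangle\asymp\begin{cases}\varepsilon(M)\,M/L&L\ge M,\\ \varepsilon(L)\sqrt{M/L}&L\le M.\end{cases}\tag{2}$$
*For F-DW and any $R_0>0$, with constants depending only on $R_0$,*
$$\langle E_{\rm DW}\rangle\asymp\varepsilon(M)\,M/L\qquad(L/M\ge R_0).\tag{3}$$
*For all $1\le m\le n$,*
$$m/n\le\varepsilon(n)/\varepsilon(m)\le C(m/n)^\delta.\tag{4}$$

Setting $\varepsilon(n)=n^\theta$ gives the first two lines of Eq. (1). Equation (4) is needed to control the short walls that F-DW permits near the sides.

## II. The Algorithm

### A. Matching and directed weights

Describe a spin configuration by the set $F$ of dual edges that separate unequal spins, as in the matching approach [7]. Its energy is a constant plus $2J(F)=2\sum_{e\in F}J_e$. Let $\partial F$ be the set of vertices of odd degree in $F$. For a connected graph with vertex set $\Omega$ and two marked vertices $s,t$, put
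$$X=\min_{\partial F=\{s,t\}}J(F)-\min_{\partial F=\emptyset}J(F).\tag{5}$$
For P-AP we have $E_{\rm DW}=2|X|$. The dual graph is a cylinder of circumference $L$ whose rows $0$ and $M$ are collapsed to $s$ and $t$.

We now give each edge $e=xy$ two positive directed weights, independently for different edges, with
$${\rm Prob}(a_{xy}>u,\ a_{yx}>v)=\varphi_e(u+v).$$
Normally $\varphi_e(u)=\varphi(u)={\rm Prob}(|J|>u)$. This function is convex, so the pair has the density $\varphi''(a_{xy}+a_{yx})$. We also allow the *shifted* laws $\varphi_e(u)=\varphi(\ell+u)/\varphi(\ell)$ with $\ell\ge0$. By log-concavity, shifting decreases $\varphi_e$ and increases $h_e=-\varphi_e'(0)$.

Fix a domain $\Lambda\subset\Omega$ and call the other vertices the boundary. The Chu–Liu–Edmonds algorithm [8] builds nested *clusters* $D\subset\Lambda$ carrying numbers $\omega_D$. It starts from single vertices with $\omega_D=0$. The *load* and the *reduced weight* of a directed edge are
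$$\ell_{xy}=\sum_{D\ni x,\ D\not\ni y}\omega_D,\qquad r_{xy}=a_{xy}-\ell_{xy},$$
and the edge is *tight* if $r_{xy}=0$.

In each step we take a maximal cluster with no tight outgoing edge and raise $\omega_D$ until it has one. Whenever tight edges form a cycle of maximal clusters, their union becomes a new cluster with $\omega=0$. The algorithm stops when no step is possible. Its outcome does not depend on the order of the steps [9]. Hence enlarging $\Lambda$ preserves all clusters and can only lower reduced weights. For $\Lambda=\Omega$, put
$$g(x)=-\sum_{D\ni x}\omega_D.$$

The *walk* from $x$ always treats the cluster at the end of the tight chain starting at $x$, and ends on reaching the boundary. This is the CLEB walk of Ray and Sen [9]. It visits a connected set and reads only weights leaving that set. Once it enters the set $\Gamma$ visited by earlier completed walks, it stays in $\Gamma$.

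After those earlier walks, all we know about an edge from $x\in\Gamma$ to $y\in\Lambda\setminus\Gamma$ is that $a_{xy}>\ell_{xy}$. So $a_{yx}$ has become stochastically smaller, while edges away from $\Gamma$ are untouched. This gives the following coupling.

**Capture principle.** A new walk can be coupled to a *fresh* walk, one in independent weights, so that they agree until the new walk enters $\Gamma$. It enters $\Gamma$ no later than the fresh walk does.

We also use the Markov chain with rates $Q_{xy}=e^{-\beta a_{xy}}$, in the manner of Freidlin and Wentzell [10]. Write $[Z]=-\lim_{\beta\to\infty}\beta^{-1}\log Z$. Let $d(x,y)$ be the least total reduced weight of a directed path in $\Lambda$ from $x$ to $y$. Let $d(x,e)$ be the same for paths leaving $\Lambda$ by the edge $e$. If $\pi$ is the stationary law on $\Omega$, then
$$[\pi(x)/\pi(y)]=g(x)-g(y),\qquad [P_x(\text{exit }\Lambda\text{ by }e)]=d(x,e).\tag{6}$$

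Indeed, the matrix-tree theorem expresses both quantities through rooted forests. A forest leaves every cluster containing no root at least once. Its weight is therefore at least the sum of these $\omega_D$ plus its reduced weights. Conversely, tight edges span a cluster towards any chosen vertex, leaving exactly once each subcluster that does not contain that vertex. This attains the first bound. For the second, choose a shortest path that visits each maximal cluster at most once, and use the tight exits of all other maximal clusters.

### B. Equivalence of the two problems

**Lemma 1.** *On any finite connected graph, $X$ has the same law as $g(t)-g(s)$.*

*Proof.* For a bounded test function, both averages are multilinear in the $\varphi_e''$ and continuous in the norm $\int_0^\infty u|\varphi_e''|\,du$. Exponentials span a dense subspace, by uniqueness of Laplace transforms. So we may take $\varphi_e(u)=e^{-\alpha_eu}$.

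Let $\alpha$ be the symmetric matrix of these rates, $\alpha_x$ its row sums, and $\alpha(D)$ the total rate of the edges leaving $D$. For imaginary $\sigma_x$ put $c_D=\alpha(D)+\sum_{x\in D}\sigma_x$. We keep $c_\Omega\ne0$ until the end.

*Directed problem.* An outcome of the algorithm has density $\prod_{\rm tight}\alpha_e\,\exp(-\sum_D\omega_D\alpha(D))$ in the $\omega_D$. Define $U_D$ by summing over all ways of building $D$. Each term is the product of $\alpha_e$ over the internal tight edges and of $1/c_{D'}$ over the clusters $D'\subseteq D$. Then, for $\sum\sigma_x=0$,
$$\Big\langle e^{\sum\sigma_xg(x)}\Big\rangle=\lim_{c_\Omega\to0}c_\Omega U_\Omega.$$

Take commuting variables with $\xi_x^2=0$, and put
$$U=\sum_DU_D\prod_{x\in D}\xi_x,\quad \partial_x=\xi_x\frac{\partial}{\partial\xi_x},\quad H=(\partial_x\partial_yU),\quad \mathcal D=\sum_x(\alpha_x+\sigma_x)\partial_x.$$
The coefficients of $\mathcal DU-{\rm tr}\,\alpha H$ are $c_DU_D$. Directed cycles of $k\geq2$ disjoint clusters are generated by ${\rm tr}(\alpha H)^k/k$. Hence
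$$\mathcal DU=\sum_x\xi_x-\log\det(1-\alpha H).\tag{7}$$
This equation determines $U$ recursively.

*Undirected problem.* Let $N$ be the set of negative bonds. Then $T=\partial N\triangle\{s\}$ is a uniform odd subset of $\Omega$, independent of the $|J_e|$. Let $\tau(x)$ be the least $|J|$-weight of an edge set with boundary $T\triangle\{x\}$. Then $X=\tau(t)-\tau(s)$.

We use the generic form of Sebő's structure for such problems [11], and verify what we need. A *certificate* is a nested family of sets containing $\Omega$, with numbers $\omega_D>0$ for $D\neq\Omega$. Each member is built from its maximal proper members $D_1,\dots,D_k$ in one of two ways.

- A *star*: $k\ge0$, and one further vertex $v$ is joined by a marked edge to each $D_i$. We require $v\in T$ exactly when $k$ is even.
- A *cycle*: $k\ge3$ is odd, and marked edges join the $D_i$ cyclically.

We require $|J_e|\ge\sum\omega_D$, summed over the members that $e$ leaves, with equality exactly on the marked edges.

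Every member meets $T$ in an odd set, so $\tau(x)\ge\sum_{D\not\ni x}\omega_D$. Equality follows by induction. In a star, use all marked edges except the one to the $D_i$ containing $x$, if there is one. In a cycle, match the $D_i$ not containing $x$ in pairs. Thus $\tau(x)={\rm const}-\sum_{D\ni x}\omega_D$.

A certificate is unique. Give a vertex the height $\tau(x)$ and an edge the height $(|J_{xy}|+\tau(x)+\tau(y))/2$. The members are then exactly the components of the sublevel sets. Each $D$ appears at the height $\tau(x)+\sum_{x\in D'\subsetneq D}\omega_{D'}$, which is the same for all $x\in D$, and persists over an interval of length $\omega_D$.

Change variables from the marked $|J_e|$ to the $\omega_D$. The Jacobian is $1$ for each star and $2$ for each cycle, and we account for the latter by orienting the cycles. Define $\tilde U_D$ like $U_D$, using certificates and an extra factor $2^{1-|D|}$. Then $\lim c_\Omega\tilde U_\Omega$ is the characteristic function of $\tau$ on the event that a certificate exists. With $p=\partial\tilde U$ and $\tilde H=\partial\partial\tilde U$, stars and odd cycles give
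$$\mathcal D\tilde U=\sum_x\xi_xe^{(\alpha p)_x/2}+\log\frac{\det(1+\alpha\tilde H/2)}{\det(1-\alpha\tilde H/2)}.\tag{8}$$

*Comparison.* Put $\eta_x=\xi_xe^{(\alpha p)_x/2}$ and $\hat U(\eta)=\tilde U+\frac14p\cdot\alpha p$. Then $d\hat U=p\cdot d\log\eta$, so $\hat U$ has gradient $p$ and Hessian $\hat H=\tilde H(1+\alpha\tilde H/2)^{-1}$. Since
$$1-\alpha\hat H=(1-\alpha\tilde H/2)(1+\alpha\tilde H/2)^{-1},$$
Eq. (8) becomes Eq. (7). Therefore $\hat U=U$.

It follows that $U_\Omega-\tilde U_\Omega$ is a polynomial in coefficients of proper subsets, which stay finite as $c_\Omega\to0$. The two limits thus agree. At $\sigma=0$ this shows that a certificate exists almost surely. For general $\sigma$ it proves the lemma. ∎

From now on $X$ denotes $g(t)-g(s)$.

### C. Reversal and conductance

Run the algorithm on all of $\Omega$. Each cluster other than $\Omega$ has one tight edge, and the weights are a unimodular linear function of the $\omega_D$ and the nonzero $r_{xy}$. Exchange $r_{xy}$ with $r_{yx}$ on every edge, keeping the $\omega_D$. This reverses every cycle and gives another valid outcome.

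The map is an involution. It preserves Lebesgue measure, each sum $a_{xy}+a_{yx}$, and $g$. In particular it preserves the law of the weights. The new weights are
$$\check a_{yx}=a_{xy}+g(x)-g(y),\tag{9}$$
and by Eq. (6) they describe the time-reversed chain. This is a zero-temperature analogue of Sabot's reversal lemma for Dirichlet environments [12].

For disjoint boundary sets $A,B$, let $V(A,B)$ be the least reduced weight of a path from $A$ through $\Lambda$ to $B$. By Eq. (6), this is $[\,\cdot\,]$ of the rate of excursions from $A$ to $B$. Define the *conductance*
$$\nu(A,B)=\lim_{u\downarrow0}\frac{{\rm Prob}(V\le u)}u=\sum_{e\text{ leaving }A}h_e\,{\rm Prob}_e(\text{the walk entering by }e\text{ ends in }B),\tag{10}$$
where ${\rm Prob}_e$ is conditioned on $a_e=0$. The second expression holds because two entering weights are both below $u$ with probability $O(u^2)$.

**Lemma 2.**

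*(a) $\nu$ is symmetric and additive. It increases when vertices of $\Lambda$ are added to $A$ or $B$, and decreases when they are added to the rest of the boundary.*

*(b) ${\rm Prob}(V(A,B)>u)\le e^{-u\nu(A,B)}$.*

*(c) If the boundary is $\{s,t\}$ and $\nu=\nu(s,t)$, then $X$ is symmetric, $|X|$ has density $\nu$ at zero, and*
$$\frac1{2\nu}\le\langle|X|\rangle\le\langle X^2\rangle^{1/2}\le\frac{\sqrt2}\nu.\tag{11}$$

*Proof.* (a) Glue the boundary into one vertex and apply the reversal, exchanging the two weights on any loop. This interchanges $V(A,B)$ and $V(B,A)$. The remaining claims follow from Eq. (10) and symmetry.

(b) Explore as in Dijkstra's algorithm. At time $u$, let $\Gamma$ consist of $A$ and the vertices at reduced distance at most $u$ from $A$. Whenever a new vertex is reached, run its walk. Given this history and $V>u$, the edges from $\Gamma$ to $B$ or to unexplored vertices have shifted laws, and the unexplored edges are fresh.

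The hazard rate of $V$ is therefore the conductance $\nu'(\Gamma,B)$ in this remaining network. By symmetry it equals $\nu'(B,\Gamma)$. Shifting only lowers the weights into $\Gamma$, so $\nu'(B,\Gamma)\ge\nu(B,\Gamma)\ge\nu(B,A)$.

(c) Put $a=V(s,t)$ and $b=V(t,s)$. Balance of the stationary flux gives $X=a-b$. Add $v\ge0$ to all weights leaving $s$, reverse as in (a), and subtract $v$ from the weights leaving $s$. Before the subtraction, the smallest of these weights is $\min(V(s,s)+v,\,b)$, where $V(s,s)$ refers to excursions returning to $s$.

We thus obtain a measure-preserving involution of $\{b>v\}$ that sends $(a,b)$ to $(b-v,a+v)$. Hence
$${\rm Prob}(a>u,\ b>v)=\Phi(u+v),\qquad\Phi(u)={\rm Prob}(a>u).$$
So $\Phi$ is convex, and integration gives ${\rm Prob}(|X|>u)=\Phi(u)$. Convexity and (b) yield $1-\nu u\le\Phi(u)\le e^{-\nu u}$, which implies Eq. (11). ∎

## III. Results

We now work on the dual square lattice. Let $B(z,r)$ be the square of radius $r$ about $z$. Lengths are rounded to integers and are taken larger than a fixed constant. The letters $c,C$ denote positive constants.

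### A. Steering the walk

**Lemma 3.** *Let $z_0,\dots,z_N$ be a polygon with axis-parallel steps of lengths $r_1\ge\dots\ge r_N$. Let $\Gamma_0$ be a connected set containing $z_0$ and a vertex at distance $r_1$ from it. With probability at least $8^{-3N}$, the walk from $z_N$ reaches $\Gamma_0$ before leaving the tube $\bigcup_iB(z_{i-1},7r_i)$.*

*Proof.* We use a reflection argument of the Russo–Seymour–Welsh type. Four lattice mirror lines pass through any vertex $z$. Suppose a connected set in $B(z,\rho)$ meets two of them. Folded into one octant, it joins the two sides of the octant. Its eight images therefore separate $z$ from the outside of $B(z,\rho)$. By symmetry, a fresh walk from $z$ hits the set before leaving $B(z,\rho)$ with probability at least $1/8$.

Take $N=1$, $z_0=0$ and $r=r_1$. Keep only a path $\gamma\subset\Gamma_0$ from $0$ to the boundary of $B(0,r)$, and make it absorbing. By symmetry we may assume that it ends at $(r,k)$ with $0\le k\le r$. Then $\gamma$ meets the vertical line and a diagonal through $(0,r)$. So with probability at least $1/8$, the walk from $(0,r)$ joins $\gamma$ inside $B(0,3r)$.

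The resulting connected set contains $0$ and $(0,r)$, which lie on different mirror lines through $(\pm r,0)$. By capture, a second walk joins either prescribed one of these points to the set inside $B(0,5r)$. A third does the same for $(0,-r)$ inside $B(0,7r)$. Each has conditional probability at least $1/8$. The order of the walks is immaterial, so the case $N=1$ follows.

For general $N$, run the walks from $z_1,z_2,\dots$ in turn, and apply this case together with capture. ∎

A *ring* is a cluster containing a circuit that winds round a given annulus or cylinder.

**Lemma 4.** *An annulus $B(z,2m)\setminus B(z,m)$, or a slab of height $L$ of the cylinder, contains a ring with probability at least $c$.*

*Proof.* Let $\rho$ be $m/100$ or $L/100$, and put the origin in the middle of a horizontal part of the region. All tubes have half-width $\rho/20$.

Apply Lemma 3 to the straight tube from the origin to column $2\rho$. In its construction, the walks started to the right of column $0.6\rho$ stay to the right of column $\rho/2$, and the later walks stay to the left of column $0.7\rho$ until captured. So the following event has probability at least $c$. The walk from the origin follows the tube, and after first reaching column $\rho$ it treats only clusters to the right of column $\rho/2$.

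Pause this walk at column $\rho$. Start a second walk at $(3\rho/2,-\rho)$. Its tube goes up to row $\rho$, continues to the right once round the region, and comes down column $\rho/4$ to row $-\rho$. With conditional probability at least $c$, the second walk follows this tube until the first captures it near column $\rho/4$.

Now resume the first walk. To the right of column $\rho/2$, the only change in its conditional weights is that edges into the second walk have become cheaper. On the event above, it therefore hits the second walk near column $3\rho/2$. This closes a tight cycle winding round the region. ∎

### B. Wide systems

In the half-plane above row $0$, consider the walk entering at the origin, under ${\rm Prob}_e$. Let $q(n)$ be the probability that it reaches distance $n$ before returning to row $0$. Define
$$\varepsilon(n)=\frac1{n\,q(n)}.$$
Since $q$ is nonincreasing, the left inequality in Eq. (4) is immediate.

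**Lemma 5.** *We have $q(2n)\ge c\,q(n)$. In an $L\times M$ rectangle with all four sides absorbing and $L\ge R_0M$,*
$$\nu({\rm bottom},{\rm top})\ge c(R_0)\,L\,q(M).$$

*Proof.* Let $p(n)\le q(n)$ be the probability that the walk reaches row $n$ before row $0$ or columns $\pm n$. We first show that $q\le Cp$.

Fix a large integer $K$, and let $n=\lfloor m/2K\rfloor$. For $|j|\le K$, let $p_j$ be the probability that the walk reaches row $n$ before row $0$ or columns $\pm Kn$, and does so within distance $n/2$ of column $jn$.

Consider a U-shaped tube. It starts at $((j-1)n,2n)$, descends to row $n/2$, crosses to column $(j+1)n$, and rises to row $m$. Taking steps proportional to the height on the way up requires only $O(\log K)$ steps. By Lemma 3, a walk follows this tube with probability at least $K^{-C}$. It then captures every walk counted by $p_j$. Hence
$$p(m)\ge K^{-C}\max_jp_j\ge K^{-C}p(n)/3.\tag{12}$$

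On each side of $B(0,n)$ there are $cK$ separated vertical tubes of width comparable to $n$, within columns $\pm Kn$. In each, independently and with probability at least $c$, a walk from row $2n$ descends to row $0$. Such a walk blocks passage below row $n$. These events are independent of the weights in $B(0,n)$, so
$$q(m)\le q(Kn)\le\sum_jp_j+Ce^{-cK}q(n).$$
Dividing by $p(m)$ and using Eq. (12) gives
$$\frac{q(m)}{p(m)}\le K^C+K^Ce^{-cK}\,\frac{q(n)}{p(n)}.$$
Fix $K$ so that the last coefficient is at most $1/2$. Iteration down to bounded sizes proves $q\le Cp$. Equation (12) then gives $q(2n)\ge p(2Kn)\ge c\,q(n)$.

In the rectangle take $n=\min(L,M)/20$, and continue the U-shaped tubes to the top side. Every entering edge in the middle half of the bottom side then contributes at least $c(R_0)p(n)\ge c(R_0)q(M)$ to Eq. (10). ∎

On the cylinder, Lemma 2(a) and Lemma 5 give $\nu(s,t)\ge cLq(M)$ for $L\ge R_0M$. Conversely, a walk from $s$ to $t$ must travel the distance $\min(L,M)/3$, so $\nu(s,t)\le CLq(M)$. By Eq. (11),
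$$\langle|X|\rangle\asymp\langle X^2\rangle^{1/2}\asymp\varepsilon(M)\,M/L\qquad(L\ge R_0M).\tag{13}$$
This proves the first line of Eq. (2).

### C. Comparison of scales

We next bound $X$ in terms of $\varepsilon(m)$, for $m\le\min(L,M)/20$. The idea is Sabot's combination of time reversal with a flow of small energy [12], applied here to boxes of size $m$. We write $O(\zeta)$ for a quantity bounded by a variable that depends only on the box under discussion and has second moment at most $C\varepsilon(m)^2$.

**A Harnack inequality.** Let $\Lambda$ have diameter at most $30m$. Cover the points at distance at least $m/4$ from its boundary by grid squares of side $m/100$. Their union is connected in every application below.

Each square is surrounded by four rectangles of aspect ratio $3$. By Lemmas 2(b) and 5, each rectangle has a lengthwise clockwise crossing of reduced weight $O(\zeta)$. Passing to $\Lambda$ only lowers this weight. The four crossings contain a directed circuit round the square, and the circuits of neighboring squares intersect. So $d=O(\zeta)$ between any two points on these circuits.

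Let $f>0$ be harmonic in $\Lambda$ for the chain. By Eq. (6), $[f(x)]\le d(x,y)+[f(y)]$. A point $x$ in a square reaches its circuit along tight edges, which bounds $[f(x)]$ above by a value on the circuit. The maximum principle bounds it below by another such value. Hence **$[f]$ varies by $O(\zeta)$ over the union of the squares.**

**Green functions.** Let $G_{\mathcal B}(x,z)$ be the expected time spent at $z$ before leaving a rectangle $\mathcal B\supset B(z,3m)$ of diameter at most $30m$. Let $S$ be the boundary of $B(z,m/2)$, and put
$$\psi(z)=\Big[\max_{x\in S}G_{B(z,m)}(x,z)\Big],\qquad\mu=\max_{x\in S}G_{\mathcal B}(x,z).$$
Let $\chi$ be the least probability, from an exit point of $B(z,m)$, of leaving $\mathcal B$ before hitting $S$. The strong Markov property gives
$$\max_SG_{B(z,m)}\le\mu\le\max_SG_{B(z,m)}+(1-\chi)\mu.$$
One crossing to the boundary of $\mathcal B$, combined with the Harnack inequality outside $S$, gives $[\chi]=O(\zeta)$. Thus $[\mu]=\psi(z)+O(\zeta)$. A second use of the Harnack inequality gives
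$$[G_{\mathcal B}(x,z)]=\psi(z)+O(\zeta)\tag{14}$$
whenever $x$ is at distance at least $m/2$ from $z$ and from the boundary of $\mathcal B$.

**Local substitutes for $g$.** Choose $N_c=\lfloor L/10m\rfloor$ columns of the cylinder, spaced at least $10m$ apart. Divide each, from $s$ to $t$, into at least two segments with lengths between $10m$ and $20m$. For a segment $zz'$, let $\mathcal B$ be the rectangle extending $3m$ beyond it in every direction, cut off at $s$ and $t$. For an interior segment define
$$Y_{\mathcal B}=[G_{\mathcal B}(z,z')]-[G_{\mathcal B}(z',z)].$$
For the first segment $sz$ define
$$Y_{\mathcal B}=\Big[\sum_xQ_{sx}G_{\mathcal B}(x,z)\Big]-[P_z(\text{exit }\mathcal B\text{ at }s)].$$
For the last segment use the negative of the corresponding expression with $t$.

Put $\psi(s)=\psi(t)=0$ and $Z_{\mathcal B}=Y_{\mathcal B}-\psi(z')+\psi(z)$. By Eq. (14), $Z_{\mathcal B}=O(\zeta)$ on interior segments. The same holds on the end segments. There the sum over $x$ is at most $\mu$ times the number of edges, by the maximum principle. One upward crossing bounds it from below. One downward crossing and the Harnack inequality bound the exit probability from below.

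Time reversal gives $\pi(x)G_{\mathcal B}(x,y)=\pi(y)\check G_{\mathcal B}(y,x)$. Hence on every segment
$$Y_{\mathcal B}+\check Y_{\mathcal B}=2\,(g(z')-g(z)).$$
The reversal preserves both $X$ and the law of the weights, so $\langle X(g(z')-g(z))\rangle=\langle XY_{\mathcal B}\rangle$. Sum along the columns. The $\psi$ terms cancel and $\langle X\rangle=0$, so
$$\langle X^2\rangle=\frac1{N_c}\Big\langle X\sum_{\mathcal B}\big(Z_{\mathcal B}-\langle Z_{\mathcal B}\rangle\big)\Big\rangle.\tag{15}$$

**Most boxes need not be read.** We can compute $X$ by running the walk from $s$ on the whole graph until $s$ and $t$ lie in one cluster. Whenever a cluster $D$ forms, delete the components of its complement that contain neither $s$ nor $t$. An excursion into such a component can only return to the cluster containing $D$, and it changes no load on a surviving edge. The deletion therefore changes neither $X$ nor the surviving parts of later clusters.

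A walk that enters a cluster completes it before leaving it. So this procedure never visits the inside of a ring that separates $\mathcal B$ from $s$ and $t$. Let $\eta_{\mathcal B}$ be the probability that it visits $\mathcal B$ or an adjacent vertex. Applying Lemma 4 in independent concentric annuli gives
$$\eta_{\mathcal B}\le\min\{1,\ C(m/\Delta)^\kappa\}$$
for some $0<\kappa<1$. Here $\Delta$ is the smaller of $L$ and the distance from $\mathcal B$ to $\{s,t\}$.

We now use the revealment argument of Schramm and Steif [13]. Split the boxes into two classes by the parity of their position in the column. Boxes in one class involve disjoint edges. Read all the weights of a box when the procedure first touches it. The conditional mean of $Z_{\mathcal B}-\langle Z_{\mathcal B}\rangle$, given everything read, is that variable itself if the box was read and zero otherwise. Within a class these are orthogonal martingale increments, with variances $\eta_{\mathcal B}{\rm Var}\,Z_{\mathcal B}$. The Cauchy–Schwarz inequality in Eq. (15) therefore gives
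$$\langle X^2\rangle\le C\,\varepsilon(m)^2\,(m/L)^2\sum_{\mathcal B}\eta_{\mathcal B}.\tag{16}$$

There are at most $CLM/m^2$ boxes. For $L=M=n$, the average of $\eta_{\mathcal B}$ is at most $C(m/n)^\kappa$. Equations (13) and (16) then give the right inequality in Eq. (4), with $\delta=\kappa/2$. Bounded $m$ and bounded $n/m$ are covered by Lemma 5.

For $L\le M$, take $m=L/20$ and use $\eta_{\mathcal B}\le1$. This gives $\langle X^2\rangle\le C\varepsilon(L)^2M/L$, the upper bound in the second line of Eq. (2).

### D. Narrow systems

For the lower bound we may assume $M\ge8L$, by Eq. (13). Choose at least $cM/L$ separated groups, each consisting of three consecutive slabs of height $L$.

Call a ring minimal if none of its subclusters is a ring. Minimal rings are disjoint, and so are ordered vertically. In each group select the *lowest* minimal ring $D$ contained in the first slab and the *highest* one $D'$ contained in the third. Both exist with probability at least $c$, by Lemma 4.

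Let $\mathcal N$ be the part of the cylinder between $D$ and $D'$, with its incident edges. Condition on the selected rings and on all weights outside these regions $\mathcal N$. The selection involves only the rings themselves and the regions below $D$ and above $D'$. It constrains $\mathcal N$ only through $a_{xy}>\ell_{xy}$ on the edges leaving the rings, where the loads come from their proper subclusters.

Contract the selected rings and subtract these loads. This does not change $X$. The regions $\mathcal N$ become independent two-terminal networks with ordinary or shifted laws, attached at cut vertices.

Differences of $g$ add across a cut vertex, because the stationary flux through it balances on each side. So $X$ is a conditionally constant term plus $\sum_{\mathcal N}X_{\mathcal N}$. The summands are independent, and they are symmetric by Lemma 2(c).

By Lemma 2(a), the conductance of $\mathcal N$ is at most that of its middle slab, which is at most $C/\varepsilon(L)$. Equation (11) gives $\langle X_{\mathcal N}^2\rangle\ge c\,\varepsilon(L)^2$ conditionally. Summing over the groups,
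$$\langle X^2\rangle\ge c\,\varepsilon(L)^2M/L.$$
Equation (11) transfers this bound to $\langle|X|\rangle$ and completes the proof of Eq. (2).

### E. F-DW boundary conditions

The dual graph is now a rectangle. Give each edge leaving it its own boundary vertex. Let $w_e=J_{ij}S_iS_j$ in the free ground state. By gauge symmetry, $w$ is a standard Gaussian vector conditioned on a convex cone. The cone consists of the weights for which every interior cycle and every boundary-to-boundary path has nonnegative weight.

For disjoint boundary sets $A,B$, let $\lambda(A,B)$ be the least $w$-weight of a path from $A$ through the interior to $B$. We first show that its density at zero, $\tilde\nu(A,B)$, equals $\nu(A,B)$.

Two distinct paths both have weight below $u$ with probability $O(u^2)$. Hence $\tilde\nu$ is a sum over paths, and is symmetric and additive. For complementary sets, $\lambda(A,A^c)$ is $|X|$ of Eq. (5) on the graph with $A$ and $A^c$ collapsed to $s$ and $t$. Lemmas 1 and 2(c) give $\tilde\nu(A,A^c)=\nu(A,A^c)$. Both functions satisfy
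$$2\nu(A,B)=\nu(A,A^c)+\nu(B,B^c)-\nu(A\cup B,(A\cup B)^c),$$
so they agree for all $A,B$.

Next, $\lambda(A,B)$ is concave in $w$. Prékopa's theorem [14], that marginals of log-concave functions are log-concave, shows that ${\rm Prob}(\lambda>u)$ is log-concave in $u$. It equals $1$ at $u=0$ and has slope $-\nu(A,B)$ there. Therefore
$$\langle\lambda(A,B)\rangle\le1/\nu(A,B).$$

Flipping all spins on one side of an interior path from bottom to top satisfies the F-DW constraint. Together with Lemma 5 this gives
$$\langle E_{\rm DW}\rangle\le2\langle\lambda({\rm bottom},{\rm top})\rangle\le C(R_0)\,\varepsilon(M)\,M/L.$$

For the lower bound, let $A$ be the part of the boundary below the middle row of spins. Any admissible wall crosses that row an odd number of times. It decomposes into cycles and boundary-to-boundary paths of nonnegative weight, and at least one of the paths joins $A$ to $A^c$. Thus $E_{\rm DW}\ge2\lambda(A,A^c)$.

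A walk entering at distance $k$ from $A^c$ reaches it with probability at most $q(k)$. Summing over the bottom and the two sides, and using Lemma 5 and Eq. (4), we find
$$\nu(A,A^c)\le CLq(M)+C\sum_{k\le M}\frac1{k\,\varepsilon(k)}\le\frac C{\varepsilon(M)}\Big(\frac LM+\sum_{k\le M}\frac{(k/M)^\delta}k\Big)\le\frac{C(R_0)}{\varepsilon(M)}\,\frac LM.$$
Equation (11) now gives the lower bound in Eq. (3). The theorem is proved. ∎

## IV. Summary and Discussion

We have compared the domain-wall energies of the two-dimensional Gaussian spin glass across shapes and boundary conditions, with constants that do not depend on the system size. The conclusions are as follows.

(i) At every fixed aspect ratio, the mean P-AP and F-DW energies have a ratio bounded above and below. Effective exponents measured between sizes $M$ and $bM$ therefore differ by $O(1/\log b)$. The discrepancy found in Ref. [1] cannot persist asymptotically.

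(ii) For both boundary conditions and every fixed $R$,
$$\frac{\log\langle E_{\rm DW}\rangle}{\log M}=\frac{\log\varepsilon(M)}{\log M}+O\Big(\frac1{\log M}\Big).$$
The upper and lower limits are thus common to all these geometries, and lie in $[-1,-\delta]$. If $\theta$ exists for one of them, it exists for all and has the same value.

(iii) The $1/R$ law for both boundary conditions and the square-root law for P-AP hold up to constants, uniformly in both $L$ and $M$. The two lengths may grow at unrelated rates.

We have not proved that the limit defining $\theta$ exists, and we give no new numerical value for it. The convergence of the rescaled energy to a function $F(R)$ also remains open, as does the F-DW form for $R\to0$ in Eq. (1). The method does not apply to bimodal bonds, for which ${\rm Prob}(|J|>u)$ is not convex and the directed weights do not exist.
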